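\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\e{{\rm e}}
\newcommand\dd{{\rm d}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\TT{{\mathbb T}}
\newcommand\la{\lessapprox}
\newcommand\ga{\gtrapprox}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Sharp enhanced dissipation for steady flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b$ be a smooth, autonomous, divergence-free velocity field on a closed surface of genus $g\ge2$. For almost every $b$, we find the rate at which advection and a diffusivity $0<\nu\ll1$ damp \emph{all} mean-free scalars. It is of order $\nu$ if $b$ has a closed streamline, and otherwise it equals
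\[
\nu^{\frac13+\frac1{3g}+o(1)} .
\]
The second case occurs for almost every field in a nonempty open set. On the flat two-torus, we give an explicit trigonometric polynomial velocity field whose rate is of order exactly $\nu^{5/9}$. The proofs renormalize the surface at the time-scale $\nu^{-1/3}$ and reduce the dissipation rate to a problem of Diophantine approximation in the first cohomology group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Advection and diffusion on surfaces}

Let $M$ be a closed, connected, oriented Riemannian surface of genus $g$, with area form $\dd A$, and let $b$ be a smooth, autonomous, divergence-free velocity field on $M$. A passive scalar carried by $b$ solves
\begin{equation}\label{AD}
\begin{cases}
\partial_t\rho^\nu+b\cdot\nabla\rho^\nu=\nu\Delta\rho^\nu,\\
\rho^\nu(0,\cdot)=\rho_0,
\end{cases}\tag{A-D}
\end{equation}
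with $\nu\in(0,1)$ and $\rho_0\in L^2$ of zero mean. Near each point we can write $b=\nabla^\perp H$. The differentials of these local Hamiltonians form a closed $1$-form $\omega$, characterized by
\[
\omega\wedge\alpha=\alpha(b)\,\dd A\qquad\text{for every $1$-form }\alpha .
\]
When $\omega$ is not exact, a streamline can be dense in $M$. We ask how fast \eqref{AD} relaxes in that situation.

\subsection{Enhanced dissipation for all data}
We measure relaxation without excluding any mean-free datum.

\begin{definition}
The \emph{dissipation rate} $\lambda(\nu)$ of $b$ is the reciprocal of the first time $t$ at which $\|\rho^\nu(t)\|_{L^2}\le\e^{-1}\|\rho_0\|_{L^2}$ for every mean-free $\rho_0$.
\end{definition}

By iteration, $\|\rho^\nu(t)\|_{L^2}\le\e^{1-\lambda(\nu)t}\|\rho_0\|_{L^2}$ for all $t\geq0$. No estimate of this form with a prefactor independent of $\nu$ can have a rate of larger order. The Poincar\'e inequality gives $\lambda(\nu)\gtrsim\nu$.

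For flows with closed streamlines, Rhines and Young \cite{RY83} predicted averaging along streamlines in a time $\nu^{-1/3}$, followed by a slow phase of duration $\nu^{-1}$. Bru\`e, Coti Zelati and Marconi \cite{BCZM} proved that no sufficiently regular global Hamiltonian on a compact surface damps all data with zero streamline average at a rate larger than $\nu^{1/3}$. Sharp rates for such data are known for shear flows \cite{BCZ17,Wei21}, and other Hamiltonians are studied in \cite{Vuk21,DJS24}. In all these cases the functions of $H$ decay slowly, so $\lambda(\nu)\asymp\nu$.

By \cite{CKRZ08}, $\lambda(\nu)/\nu\to\infty$ exactly when $b\cdot\nabla$ has no nonconstant eigenfunction in $H^1$. Several classes of smooth steady flows in two dimensions have this property:
\begin{itemize}
\item certain time changes of linear flows on $\TT^2$, see \cite{CKRZ08};
\item Kochergin's mixing flows, which have degenerate stagnation points \cite{Koc75};
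\item typical minimal flows with nondegenerate saddles in higher genus, which are weakly mixing but not mixing \cite{Ulc09,Ulc11}.
\end{itemize}
Polynomial decay of correlations is known for some Kochergin flows \cite{Fay01}, and the general results of \cite{CZDE20,FI19} turn mixing rates into lower bounds on $\lambda(\nu)$. They do not give matching upper bounds. To our knowledge, no sharp power law $\lambda(\nu)=\nu^{a+o(1)}$ with $a<1$ has been established for a smooth steady flow in two dimensions.

\subsection{Typical flows}
We say that a property holds for \emph{almost every} $b$ if it holds with probability one for every random field
\begin{equation}\label{eq:random}
b=b_0+\sum_{j\ge1}\xi_je_j
\end{equation}
of the following kind. The fields $b_0,e_j$ are smooth and divergence-free, and the $e_j$ span a $C^\infty$-dense subspace of the divergence-free fields. The $\xi_j$ are independent real random variables with densities, and the series converges almost surely in $C^\infty$. This includes all Gaussian measures of full support.

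\begin{theorem}\label{thm:typical}
Let $g\ge2$. For almost every $b$, the following holds as $\nu\to0$.
\begin{enumerate}
\item If $b$ has a closed streamline, then $\lambda(\nu)\asymp\nu$.
\item If $b$ has no closed streamline, then
\begin{equation}\label{eq:main}
\lambda(\nu)=\nu^{\frac13+\frac1{3g}+o(1)} .
\end{equation}
\end{enumerate}
The second case holds for almost every $b$ in a neighborhood of any harmonic vector field with nondegenerate zeros.
\end{theorem}

Here a closed streamline is a nonconstant periodic orbit. Harmonic fields are the irrotational steady Euler flows. Harmonic fields with nondegenerate zeros exist for every metric, since a generic holomorphic $1$-form has simple zeros.

The exponent in \eqref{eq:main} depends only on the topology of $M$. It takes the values $\frac12,\frac49,\frac5{12},\dots$, which decrease to the exponent $\frac13$ of \cite{RY83,BCZM}. In particular, for every $\eps>0$ there is a smooth steady two-dimensional flow that damps every mean-free scalar at rate at least $\nu^{1/3+\eps}$, for all small $\nu$. We do not estimate the $o(1)$, and we make no claim about the exceptional fields.

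\subsection{A flow on the torus}
For $g\le1$, almost every field has $\lambda(\nu)\asymp\nu$. Indeed, it either has an elliptic point or is smoothly conjugate to a linear flow on the torus, by Kolmogorov's theorem \cite{Kol53}. In both cases it has a smooth nonconstant eigenfunction. One degenerate stagnation point is enough to change this.

\begin{theorem}\label{thm:torus}
Let $\vartheta$ be a badly approximable number, for instance $\vartheta=\sqrt2$. On $\TT^2=\RR^2/(2\pi\ZZ)^2$, let $b=\nabla^\perp H$, where
\[
H(z)=z_1+\vartheta z_2-\tfrac13\sin z_1\,(2+\cos z_2)-\tfrac{\vartheta}3\sin z_2\,(2+\cos z_1).
\]
There is $C=C(\vartheta)$ such that, for all sufficiently small $\nu$,
\[
C^{-1}\nu^{5/9}\le\lambda(\nu)\le C\nu^{5/9}.
\]
\end{theorem}

This is a Kochergin flow whose Fourier modes all satisfy $|k_1|,|k_2|\le1$.

\subsection{Origin of the exponents}
In a time $N=\nu^{-1/3}$, a particle travels a distance $N$ along its streamline and diffuses a distance $1/N$ across it. For the flows above, boundedly many strips of these dimensions cover $M$, after a slight adjustment of $N$. A solution that survives much longer must therefore have almost constant modulus.

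Its phase can survive. Suppose that the phase rotates with frequency $\mu$, and consider the travel times along $2g$ basic cycles made of such strips. If $\mu$ times this vector is within $\delta$ of $2\pi\ZZ^{2g}$, the solution loses a fraction $\delta^2$ of its energy in each time $N$. The stagnation points make the travel times uncertain by $N^\gamma$, where $\gamma=0$ in Theorem \ref{thm:typical} and $\gamma=1/3$ in Theorem \ref{thm:torus}. So we also need $|\mu|N^\gamma\le\delta$. Dirichlet's principle gives a nontrivial solution when $\delta^{2g}=N^{\gamma-1}$, which suggests
\[
\lambda(\nu)\sim\frac{\delta^2}N=\nu^{\frac13+\frac{1-\gamma}{3g}} .
\]
Sections \ref{sec:flat} and \ref{sec:rate} make this reduction rigorous in both directions. It is a diffusive counterpart of Veech's criterion for eigenvalues of interval exchanges \cite{Vee84}, which underlies the weak mixing results of \cite{AF07}; see \cite{For22} for a quantitative cohomological approach without diffusion. Sections \ref{sec:torus} and \ref{sec:typical} show that Dirichlet's bound is sharp for our flows.

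\section{Flat coordinates and approximate clocks}\label{sec:flat}

We treat both theorems in coordinates that straighten the streamlines. See \cite{Zor06} for background on translation surfaces.

\begin{definition}\label{def:flat}
A \emph{flat model} for $b$, with exponent $\gamma\in[0,1/3]$, consists of a finite nonempty set $\Sigma\subset M$ and a smooth closed $1$-form $\omega^*$ with the following properties.
\begin{enumerate}
\item Local primitives $(x,y)$ of $(\omega,\omega^*)$ are oriented charts on $M\setminus\Sigma$. They define a translation surface $X=(\omega,\omega^*)$ with cone angle $2\pi$ or $4\pi$ at each point of $\Sigma$.
\item The metric $\dd x^2+\dd y^2$ is quasiconformal to the metric of $M$.
\item Write $\dd A=m\,\dd x\,\dd y$, and let $r$ be the flat distance to $\Sigma$. For each $p\in\Sigma$ there is $\kappa_p>0$ such that $\nabla^j(m-\kappa_pr^{-1-\gamma})=o(r^{-1-\gamma-j})$ at $p$, for $j=0,1,2$.
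\end{enumerate}
\end{definition}

From now on $\nabla=(\partial_x,\partial_y)$, and integrals of functions are taken with respect to $\dd x\,\dd y$ unless stated otherwise. We write $\|\cdot\|$ for the norm of $L^2(\dd A)$ and $\|\cdot\|_\flat$ for that of $L^2(\dd x\,\dd y)$. Since $m\asymp r^{-1-\gamma}$, we have $\|u\|_\flat\lesssim\|u\|$ for functions. For a $1$-form $\alpha=\alpha_x\dd x+\alpha_y\dd y$, property (2) makes $\|\alpha\|_\flat$ comparable to the Riemannian $L^2$ norm.

Write \eqref{AD} as $\partial_t\rho^\nu+L\rho^\nu=0$. Since $b=m^{-1}\partial_y$,
\begin{equation}\label{eq:L}
mLu=\partial_yu-\nu\dv(\mathsf A\nabla u),
\end{equation}
where the symmetric matrix $\mathsf A$ is bounded, uniformly elliptic, and smooth outside $\Sigma$.

For $N\ge1$, let $X_N=(N\omega,\omega^*/N)$ be the surface with coordinates $(Nx,y/N)$. Its Hodge norm on $H^1(M;\RR)$ is
\begin{equation}\label{eq:hodge}
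\|c\|_N^2=\min_{\alpha\in c}\int\big(N^{-2}\alpha_x^2+N^2\alpha_y^2\big),
\end{equation}
where the minimum is over closed $L^2$ forms. We assume that $X_N$ lies in a fixed compact subset of its stratum of translation surfaces for all $N$ in a set of \emph{good scales}. We consider two settings.
\begin{itemize}
\item[(T)] $\gamma>0$, and every $N\ge1$ is good.
\item[(S)] $\gamma=0$, and the good scales are powers of two $N_1<N_2<\cdots$ with $\ln N_{k+1}/\ln N_k\to1$.
\end{itemize}
The notation $U\la V$ means $U\le CV$ in setting (T), and $U\le N^{o(1)}V$ in setting (S). The implicit factors never depend on the functions and frequencies being estimated. We write $U\approx V$ if $U\la V\la U$. Given a small $\nu$, we let $N$ be the largest good scale with $N\le\nu^{-1/3}$. Thus $\nu\approx N^{-3}$.

For $\eta\in H^1(M;\RR)$, define
\begin{equation}\label{eq:D}
D_N(\eta)=\min\big\{\|t\eta-c\|_N+N^\gamma|t|\ :\ t\in\RR,\ c\in2\pi H^1(M;\ZZ)\setminus\{0\}\big\}.
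\end{equation}
Both theorems rest on the following formula.

\begin{proposition}\label{prop:key}
Assume {\rm(T)} or {\rm(S)}, and let $\eta_N$ be the class constructed in Lemma \ref{lem:clock} below. Then
\[
\lambda(\nu)\approx\frac{D_N(\eta_N)^2}{N}\qquad\text{and}\qquad D_N(\eta_N)\lesssim N^{-\frac{1-\gamma}{2g}} .
\]
\end{proposition}

\subsection{Geometry at a good scale}
By compactness, there is $s\in(0,1)$, independent of the good scale $N$, with the following properties.

For $0<a\le10$, let $S_a$ be the union of the squares of side $2as$ in $X_N$ centered at the points of $\Sigma$. Its components are disjoint embedded discs. In the coordinates of $X$, each consists of two or four half-rectangles
\[
\{|x|<as/N,\ 0\le\pm y<asN\},
\]
glued along $y=0$. The set $\{r<s/N\}$ lies in $S_1$, and on this set $r=\sqrt{x^2+y^2}$.

There are boundedly many \emph{regular rectangles} $Q$. These are embedded rectangles of width $s/N$ and height $sN$, disjoint from $S_1$, whose concentric halves $\frac12Q$ cover $M\setminus S_2$. There is also a Lipschitz partition of unity $\{\chi_j\}$ with boundedly many elements and
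\[
|\partial_x\chi_j|\lesssim N,\qquad|\partial_y\chi_j|\lesssim N^{-1}.
\]
Each $\chi_j$ is compactly supported in a component of $S_3$, or in $\frac12Q_j$ for a regular rectangle $Q_j$.

Finally, the Poincar\'e constant of $X_N$ is bounded. In the norm $\|\cdot\|_N$, the lattice $2\pi H^1(M;\ZZ)$ has bounded covolume and its nonzero elements have length $\gtrsim1$.

\begin{lemma}\label{lem:hodge}
Every closed $L^2$ form $\alpha$ satisfies
\[
N\Big|\int_M\omega\wedge\alpha\Big|\lesssim\|[\alpha]\|_N\lesssim\int_{M\setminus S_3}\big(N^{-1}|\alpha_x|+N|\alpha_y|\big).
\]
\end{lemma}

\begin{proof}
The first bound follows from $\omega\wedge\alpha=\alpha_y\,\dd x\,\dd y$. For the second, write $\|[\alpha]\|_N=\int\alpha\wedge h$, with $h$ harmonic and of unit norm on $X_N$. By the mean value property, $h$ is bounded on $X_N\setminus S_2$. Subtract from $h$ the differential of a primitive of $h$ on $S_4$, cut off between $S_3$ and $S_4$. The result is a cohomologous form that is bounded on $X_N$ and vanishes on $S_3$.
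\end{proof}

\subsection{Construction of a clock}
A clock is a closed form $\alpha$ with $\alpha(b)=1$, that is, $\alpha_y=m$. We construct an approximate one. Using smooth radial cutoffs, split $m=m_0+m_1+m_2$ into nonnegative parts supported in
\[
\{r\ge s/(2N)\},\qquad\{N^{-3}/2\le r\le s/N\},\qquad\{r\le N^{-3}\},
\]
respectively. On the regular rectangle or component of $S_3$ associated with $\chi_j$, let $\tau_j$ solve $\partial_y\tau_j=m_0$ and vanish on the central horizontal segments $y=0$. Then
\begin{equation}\label{eq:tau}
|\tau_j|\lesssim N,\qquad|\nabla\tau_j|\la N^{1+\gamma}.
\end{equation}
Indeed, $r+1/N$ changes by a bounded factor along horizontal segments of length $\lesssim1/N$. Our rectangles and half-rectangles are embedded, so every vertical segment $\sigma$ in one of them satisfies
\begin{equation}\label{eq:vertical}
\int_\sigma(r+1/N)^{-q}\,\dd y\lesssim N\int_M(r+1/N)^{-q}.
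\end{equation}
The right-hand side is $\lesssim N$ for $q=1+\gamma$, and $\la N^{1+\gamma}$ for $q=2+\gamma$.

\begin{lemma}\label{lem:clock}
For every large good scale $N$ there is a closed $L^2$ form $\alpha^N$ such that
\begin{equation}\label{eq:clock}
\|\alpha^N_y-m_0\|_\flat\la N^{\gamma-1},\qquad\|\alpha^N\|_\flat\la N^{1+\gamma}.
\end{equation}
Its class $\eta_N=[\alpha^N]$ satisfies $\|\eta_N\|_N\asymp N$.
\end{lemma}

\begin{proof}
The form $\beta=\sum\chi_j\,\dd\tau_j$ has $\beta_y=m_0$ and $|\beta|\la N^{1+\gamma}$. Since $\sum\partial_x\chi_j=0$,
\[
\dd\beta=-\sum_j\partial_y\chi_j\,\partial_x\tau_j\ \dd x\wedge\dd y .
\]
This density has zero integral and is $\la N^\gamma$. Solving a Poisson equation on $X_N$ gives a form $\beta'$ with $\dd\beta'=\dd\beta$ whose $L^2(X_N)$ norm is $\la N^\gamma$. Then $\alpha^N=\beta-\beta'$ satisfies \eqref{eq:clock}. Moreover, $\int\omega\wedge\alpha^N\to\int_M\dd A$ and $\int|\alpha^N_y|\lesssim1$. The last claim follows from Lemma \ref{lem:hodge}.
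\end{proof}

\subsection{Near the stagnation points}
The part $m_1$ can be removed with the help of transversal diffusion.

\begin{lemma}\label{lem:near}
There are a Lipschitz function $\zeta$ and bounded functions $V,f$ on $X$ such that
\[
\partial_y\zeta=m_1+N^{-3}\partial_xV+f
\]
and
\begin{equation}\label{eq:near}
|f|\la N^{\gamma-1},\quad|\zeta|\la N,\quad|\nabla\zeta|^2+V^2\la N^4m,\quad\|\nabla\zeta\|_\flat+\|V\|_\flat\la N^{1+\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\epsilon=N^{-3}$ and consider an upper half-rectangle of $S_3$. Extend $m_1$ by zero to the upper half-plane, and solve
\[
\partial_y\zeta_0-\epsilon\,\partial_x^2\zeta_0=m_1,\qquad\zeta_0(\cdot,0)=0 .
\]
Let $d=\epsilon+|x|+\sqrt{\epsilon y}$. Decompose $m_1$ smoothly into pieces supported in $r\asymp\varrho$, with $\varrho$ dyadic and $\epsilon\lesssim\varrho\lesssim1/N$. At a fixed height $y'\lesssim\varrho$, such a piece is a $C^2$ bump of width $\varrho$ and size $\varrho^{-1-\gamma}$. For $j\le2$, the $j$-th derivative of its heat evolution at height $y\geq y'$ is therefore
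\[
\lesssim\varrho^{-\gamma}\big(\varrho+|x|+\sqrt{\epsilon(y-y')}\big)^{-1-j}\lesssim\varrho^{-\gamma}(\varrho+d)^{-1-j},
\]
where we used $\epsilon y'\lesssim\varrho^2$. Integrating in $y'$ and summing gives
\[
|\partial_x^j\zeta_0|\lesssim\sum_\varrho\varrho^{1-\gamma}(\varrho+d)^{-1-j}\la d^{-\gamma-j}.
\]
Since $d\lesssim r$ on the support of $m_1$, the equation also gives $|\partial_y\zeta_0|\la d^{-1-\gamma}$.

Let $\chi$ be a cutoff between $S_2$ and $S_3$, with bounded gradient on $X_N$, and set
\[
\zeta=\chi\zeta_0,\qquad V=\chi\,\partial_x\zeta_0,\qquad f=\zeta_0\,\partial_y\chi-\epsilon\,\partial_x\chi\,\partial_x\zeta_0 .
\]
On lower half-rectangles, do the same with the sign of the diffusion reversed. The pieces of $\zeta$ vanish at $y=0$, so they glue to a Lipschitz function.

We have $d\lesssim1/N$ on $S_3$, and $d\asymp1/N$ where $\nabla\chi\ne0$. Hence
\[
|f|\la N^{\gamma-1},\qquad|\zeta|\la N^{3\gamma},\qquad|\nabla\zeta|+|V|\la d^{-1-\gamma}.
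\]
Since $d^2\gtrsim\epsilon r$, we get $d^{-2-2\gamma}\lesssim N^{3+3\gamma}m$. Finally,
\[
\int_{S_3}d^{-2-2\gamma}\lesssim\int_0^{3N}(\epsilon y)^{-\frac12-\gamma}\,\dd y\lesssim N^{2+2\gamma}.
\]
As $\gamma\le1/3$, this proves \eqref{eq:near}.
\end{proof}

\section{Dissipation and the role of integer classes}\label{sec:rate}

This section proves Proposition \ref{prop:key}. Let
\[
\Psi=\inf\big\{\|(L-i\mu)u\|:\ \mu\in\RR,\ u\text{ smooth and mean-free},\ \|u\|=1\big\}.
\]
The operator $L$ is $m$-accretive on mean-free functions, so Wei's theorem \cite{Wei21} gives $\|\e^{-tL}\|\le\e^{\pi/2-\Psi t}$. Conversely, writing the resolvent as a Laplace transform gives $\Psi\ge\lambda(\nu)/\e$. Thus
\begin{equation}\label{eq:wei}
\lambda(\nu)\asymp\Psi .
\end{equation}

For $0<\delta\le1$, a \emph{$\delta$-quasimode with frequency $\mu$} is a smooth complex function $u$ with
\[
\|u\|=1,\qquad\|\nabla u\|_\flat\le\delta N,\qquad\|(L-i\mu)u\|\le\delta/N .
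\]
If $\|u\|=1$ and $\|(L-i\mu)u\|=\eps$, the energy identity gives $\nu\|\nabla u\|_\flat^2\lesssim\eps$. Hence
\begin{equation}\label{eq:delta}
\delta:=\max\big\{(N\eps)^{1/2},\|\nabla u\|_\flat/N\big\}\approx(N\eps)^{1/2},
\end{equation}
and $u$ is a $\delta$-quasimode whenever $\delta\le1$.

\subsection{Transport in thin rectangles}

\begin{lemma}\label{lem:rect}
Let $R=J\times I$ be a rectangle at positive distance from $\Sigma$, of width $w$ and height $\ell\ge w$. Let $\tau$ satisfy $\partial_y\tau=m$ and $w|\mu||\nabla\tau|\le1$ on $R$. For smooth $u$, put $v=u\e^{-i\mu\tau}$ and
\[
E(R)=\Big(w+\frac{\nu\ell}w\Big)\fint_R|\nabla u|+\ell\fint_Rm\,|(L-i\mu)u| .
\]
Then
\begin{equation}\label{eq:rect1}
\fint_I\fint_I\sup_\psi\Big|\fint_J\psi(x)\big(v(x,y)-v(x,y')\big)\dd x\Big|\,\dd y\,\dd y'\lesssim E(R),
\end{equation}
where the supremum is over complex $\psi$ that vanish on $\partial J$ and satisfy $w|\psi'|\le1$. Moreover, for some constant $a$,
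\begin{equation}\label{eq:rect2}
\fint_R|v-a|\lesssim E(R)+w|\mu|\sup_R|\nabla\tau|\fint_R|u| .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:L},
\[
\partial_yv=\e^{-i\mu\tau}\big(\nu\dv(\mathsf A\nabla u)+m(L-i\mu)u\big).
\]
Multiply by $\psi/w$, integrate over the part of $R$ between the heights $y'$ and $y$, and integrate the divergence by parts. Since $|\nabla(\psi\e^{-i\mu\tau})|\lesssim1/w$, the interior terms are $\lesssim E(R)$. The boundary terms are $\lesssim\nu\fint_J(|\nabla u|(x,y)+|\nabla u|(x,y'))\dd x$. These bounds do not depend on $\psi$, and averaging gives \eqref{eq:rect1}.

Now fix an admissible $\psi\ge0$ with $\fint_J\psi\asymp1$. At each height, $v$ differs from its $\psi$-weighted average by at most $w\fint_J|\partial_xv|$. Together with \eqref{eq:rect1}, this gives \eqref{eq:rect2}.
\end{proof}

\begin{lemma}\label{lem:poincare}
For every smooth $u$ there is a constant $a$ such that
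\[
\int|u-a|\la N^{-1}\int|\nabla u|+N\int|Lu|\,\dd A .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:rect2} with $\mu=0$ on each regular rectangle, and recall that $\nu N^2\approx N^{-1}$. Two regular rectangles whose halves meet overlap in a set of area $\gtrsim1$. Since $M\setminus S_2$ is connected, we obtain the estimate on $M\setminus S_2$ with a single constant. Each horizontal segment crossing a half-rectangle of $S_4$ has at least half of its length outside $S_2$. The one-dimensional Poincar\'e inequality on these segments extends the estimate to $S_2$.
\end{proof}

\subsection{The modulus of a quasimode}
The next lemma shows that a quasimode is evenly spread and cannot concentrate at the stagnation points.

\begin{lemma}\label{lem:modulus}
Let $u$ be a $\delta$-quasimode with any frequency, and let $k^2=\fint_M|u|^2\,\dd x\,\dd y$, $k\geq0$. Then
\[
\big\||u|-k\big\|_\flat^2\la\delta\qquad\text{and}\qquad1\la k^2+\delta .
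\]
\end{lemma}

\begin{proof}
Let $q=|u|^2$. Then
\[
mLq=2m\operatorname{Re}\big(\bar u(L-i\mu)u\big)-2\nu\,\mathsf A\nabla u\cdot\nabla\bar u,
\]
so $\int|Lq|\,\dd A\la\delta/N$. Also $\int|\nabla q|\lesssim\delta N$. Lemma \ref{lem:poincare} gives $\int|q-k^2|\la\delta$, and the first claim follows from $(|u|-k)^2\le|q-k^2|$.

Let $\psi$ be Lipschitz, with $|\psi|\la N$ and $|\nabla\psi|^2\la N^4m$. By \eqref{eq:L},
\begin{equation}\label{eq:test}
\Big|\int q\,\partial_y\psi\Big|\lesssim\sup|\psi|\int|Lq|\,\dd A+\nu\|\nabla u\|_\flat\|u\nabla\psi\|_\flat\la\delta .
\end{equation}
By \eqref{eq:tau}, we may take $\psi=\sum\chi_j\tau_j$, for which $\partial_y\psi=m_0+O(1)$. This gives $\int qm_0\la k^2+\delta$. We may also take $\psi=\zeta$ from Lemma \ref{lem:near}. Since
\[
N^{-3}\Big|\int V\partial_xq\Big|\lesssim N^{-3}\|\nabla u\|_\flat\|uV\|_\flat\la\delta,
\]
we get $\int qm_1\la k^2+\delta$. Finally, $r^{-1-\gamma}$ belongs to $L^p$ for some $p>1$. The Sobolev--Poincar\'e inequality, rescaled to $\{r<2N^{-3}\}$, therefore gives
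\[
\int qm_2\lesssim\int_{\{N^{-3}<r<2N^{-3}\}}qm+N^{-3(1-\gamma)}\|\nabla u\|_\flat^2\lesssim\int qm_1+\delta^2 .
\]
The second claim follows because $\int qm=1$.
\end{proof}

\begin{lemma}\label{lem:zero}
A mean-free $\delta$-quasimode with frequency zero has $\delta\ga1$. Consequently, $\|L^{-1}\|\la N$ on mean-free functions.
\end{lemma}

\begin{proof}
Let $u$ be such a quasimode, and take $a$ from Lemma \ref{lem:poincare}. Since $u$ is mean-free, $\|u-a\|\ge1$. Thus $v=(u-a)/\|u-a\|$ is a $\delta$-quasimode with $\int|v|\la\delta$. Apply Lemma \ref{lem:modulus} to $v$. Its first estimate gives $k\la\delta^{1/2}$, and its second gives $1\la\delta$. The bound on $L^{-1}$ follows from \eqref{eq:delta}.
\end{proof}

\begin{remark}
Since $\int_0^t\rho^\nu\,\dd t'=L^{-1}(\rho_0-\rho^\nu(t))$, the time averages of a solution relax within a time $\la\nu^{-1/3}$, much sooner than the solution itself. Qualitative enhancement for time averages is studied in \cite{SW26}.
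\end{remark}

\subsection{Upper bound on the dissipation rate}

\begin{lemma}\label{lem:upper}
We have $D_N(\eta_N)\lesssim N^{-(1-\gamma)/(2g)}$ and $\lambda(\nu)\la D_N(\eta_N)^2/N$.
\end{lemma}

\begin{proof}
Since $\|\eta_N\|_N\asymp N$, the symmetric convex set
\[
\{t\eta_N+e:\ |t|\le\delta N^{-\gamma},\ \|e\|_N\le\delta\}
\]
has volume $\gtrsim\delta^{2g}N^{1-\gamma}$. Minkowski's theorem gives the first bound.

Now let $\delta=D_N(\eta_N)$, and let $t,c$ attain the minimum in \eqref{eq:D}. Since $\|c\|_N\gtrsim1$, we have $|t|\gtrsim1/N$. Let $\beta$ be the minimizer in \eqref{eq:hodge} for the class $c-t\eta_N$, and put
\[
\alpha'=t\alpha^N+t\,\dd\zeta+\beta\in c .
\]
Lemmas \ref{lem:clock} and \ref{lem:near} give
\begin{equation}\label{eq:trial}
\alpha'_y=tm+tN^{-3}\partial_xV+mF,\qquad\|F\|\la\delta/N,\qquad\|\alpha'\|_\flat+|t|\|V\|_\flat\la\delta N .
\end{equation}
Here the term $-tm_2/m$ in $F$ has norm $\lesssim\delta N^{-\gamma}N^{-3(1-\gamma)/2}\le\delta/N$.

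The operator $L$ is invertible on mean-free functions. Hence there are a smooth closed form $\alpha\in c$ and a constant $\mu$ such that $\alpha(b)-\nu\dv_M\alpha=\mu$, where $\dv_M$ is the Riemannian divergence. Write $\alpha=\alpha'+\dd\varphi$ with $\varphi\in H^1$. For every $\psi\in H^1$,
\[
\int\big(\psi\,\partial_y\varphi+\nu\mathsf A\nabla\varphi\cdot\nabla\psi\big)
=\int(\mu-t-F)\psi\,\dd A-\int\big(\nu\mathsf A\alpha'\cdot\nabla\psi-tN^{-3}V\partial_x\psi\big).
\]
Taking $\psi=1$ shows that $\mu-t$ is the mean of $F$. In particular, $|\mu|\gtrsim1/N$.

Let $\varphi_1=L^{-1}(\mu-t-F)$. Lemma \ref{lem:zero} and the energy identity give $\nu\|\nabla\varphi_1\|_\flat^2\la N\|F\|^2$, so $\|\nabla\varphi_1\|_\flat\la\delta N$. Testing the equation for $\varphi-\varphi_1$ with $\varphi-\varphi_1$ and using \eqref{eq:trial} gives $\|\nabla(\varphi-\varphi_1)\|_\flat\la\delta N$. Therefore
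\[
\sigma:=\nu\int_M|\alpha|_M^2\,\dd A\la\delta^2/N .
\]

The periods of $\alpha$ lie in $2\pi\ZZ$, so $u=\exp(i\int\alpha)$ is a smooth function on $M$. It satisfies
\[
|u|=1,\qquad Lu=i\mu u+\nu|\alpha|_M^2\,u .
\]
Integrating the equation gives $|\int u\,\dd A|\le\sigma/|\mu|=o(1)$. Since $\e^{-TL}$ is a contraction on $L^1(\dd A)$,
\[
\|\e^{-TL}u-\e^{-i\mu T}u\|_{L^1(\dd A)}\le T\sigma\qquad\text{for all }T\geq0 .
\]
Let $\rho_0$ be $u$ minus its mean. By the Cauchy--Schwarz inequality, $\|\e^{-TL}\rho_0\|\ge(1-CT\sigma-o(1))\|\rho_0\|$. The same then holds for the real or the imaginary part of $\rho_0$. Hence $\lambda(\nu)\lesssim\sigma$.
\end{proof}

\subsection{Lower bound on the dissipation rate}
In the next two lemmas, $u$ is a $\delta$-quasimode with frequency $\mu$, and $\delta\le N^{-c_0}$ for a fixed $c_0>0$. By Lemma \ref{lem:modulus},
\begin{equation}\label{eq:spread}
\fint_B|u|\ga1\qquad\text{for sets $B$ of flat area }\ga1 .
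\end{equation}
We first use the shear near a stagnation point to exclude large frequencies.

\begin{lemma}\label{lem:shear}
We have $N^\gamma|\mu|\la\delta$.
\end{lemma}

\begin{proof}
The imaginary part of $\langle(L-i\mu)u,u\rangle$ gives $|\mu|\lesssim\delta N$. Let $n$ be the largest good scale with $n\le N$ and $|\mu|n^{1+\gamma}\le N$. Then $n$ is at least a positive power of $N$, and
\[
\theta:=|\mu|n^{1+\gamma}/N\approx\min\{1,N^\gamma|\mu|\}.
\]
It suffices to prove that $\theta\la\delta$.

At scale $n$, the set $S_1$ contains a rectangle $\{0<x<s/n,\ |y|<sn\}$ whose point $(0,0)$ lies in $\Sigma$. On this rectangle, put $\tau(x,y)=\int_0^ym(x,y')\,\dd y'$, and let $y_0=s/(2n)$. Definition \ref{def:flat}(3) gives, for $0<x\le y_0$,
\[
\mp\partial_x\tau(x,\pm y_0)\asymp x^{-1-\gamma},\qquad|\nabla\tau(x,y)|\lesssim x^{-1-\gamma}\quad\text{for }|y|\le y_0 .
\]
Where $|y|\ge y_0$ we have $r\gtrsim1/n$. By \eqref{eq:vertical} at scale $n$, this region contributes $\la n^{1+\gamma}$ to $\nabla\tau$. We can therefore choose $d\approx1/n$, with $2d\leq y_0$, so small that on $R_d=(d,2d)\times(-sn,sn)$
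\begin{equation}\label{eq:shear}
|\nabla\tau|\lesssim d^{-1-\gamma},\qquad\mp\partial_x\tau\asymp d^{-1-\gamma}\quad\text{for }\pm y\ge y_0 .
\end{equation}
Divide $(d,2d)$ into equal intervals $J$ of length $w\approx1/N$, chosen so that $w|\mu|\sup_{R_d}|\nabla\tau|\le1/2$. Then $w|\mu|d^{-1-\gamma}\approx\theta$.

Fix $J$ and heights $y>y_0$, $y'<-y_0$. Put $\Theta(x)=\tau(x,y)-\tau(x,y')$, so that $-\Theta'\asymp d^{-1-\gamma}$. Let $\chi\ge0$ be a standard bump function on $J$ with $\fint_J\chi=1$. The phase $\mu\Theta$ varies by at most $1$ on $J$, so
\[
\fint_Jw\chi'=0,\qquad\Big|\fint_Jw\chi'\e^{-i\mu\Theta}\Big|=w|\mu|\Big|\fint_J\chi\Theta'\e^{-i\mu\Theta}\Big|\approx\theta .
\]
A fixed multiple of $\psi=w\chi'\e^{i\mu\tau(\cdot,y')}$ is admissible in \eqref{eq:rect1}, and
\[
\fint_J\psi\big(v(\cdot,y)-v(\cdot,y')\big)=\fint_Jw\chi'\big(u(\cdot,y)\e^{-i\mu\Theta}-u(\cdot,y')\big).
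\]
At each of the two heights, replace $u$ by its average over $J$. The error is $\lesssim w\fint_J|\nabla u|$ at that height. The term at height $y'$ then vanishes, and the term at height $y$ has modulus $\approx\theta|\fint_Ju(\cdot,y)|$. Average over $y$, $y'$ and $J$, and use \eqref{eq:rect1}. Since $R_d$ has area $\approx1$, we obtain
\[
\theta\fint_{R_d\cap\{y>y_0\}}|u|\la\Big(w+\frac{\nu n}w\Big)\fint_{R_d}|\nabla u|+n\fint_{R_d}m\,|(L-i\mu)u|\la\delta .
\]
The claim follows from \eqref{eq:spread}.
\end{proof}

\begin{lemma}\label{lem:integer}
There is $c\in2\pi H^1(M;\ZZ)$ such that $\|\mu\eta_N-c\|_N\la\delta$.
\end{lemma}

\begin{proof}
On a regular rectangle $Q_j$ we have $m=m_0$. By \eqref{eq:tau} and Lemma \ref{lem:shear}, $N^{-1}|\mu||\nabla\tau_j|\la\delta$ there. So \eqref{eq:rect2} gives constants $a_j$ with
\[
\int_{Q_j}|u-a_j\e^{i\mu\tau_j}|\la\delta .
\]
By \eqref{eq:spread}, $|a_j|\approx1$.

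Let $\theta_j$ be the primitive of $\alpha^N$ on $Q_j$ with the same mean as $\tau_j$. By \eqref{eq:tau}, \eqref{eq:clock} and the Poincar\'e inequality on the square $Q_j\subset X_N$, we have $\int_{Q_j}|\theta_j-\tau_j|\la N^\gamma$. Hence the functions $v_j=a_j\e^{i\mu\theta_j}$ satisfy $\int_{Q_j}|u-v_j|\la\delta$.

A point of $\frac12Q_i\cap\frac12Q_j$ is the center of a rectangle of area $\gtrsim1$ contained in $Q_i\cap Q_j$. On that rectangle $v_j/v_i$ is constant, and so $|v_j/v_i-1|\la\delta$. Near $M\setminus S_3$, define $v=\sum\chi_jv_j$, summing over the regular rectangles. Locally,
\[
v=v_i(1+h),\qquad h=\sum_j\chi_j\,(v_j/v_i-1),
\]
and both $h$ and its gradient on $X_N$ are $\la\delta$. The forms $\dd\arg(1+h)$ agree on overlaps. They define a closed form $\beta$ whose pointwise norm on $X_N$ is $\la\delta$. Moreover, $\mu\alpha^N+\beta=\dd\arg v$ has periods in $2\pi\ZZ$.

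Around each component of $\partial S_3$, the period of $\alpha^N$ vanishes and that of $\beta$ is $\la\delta$. The latter lies in $2\pi\ZZ$, so it vanishes too. Thus $\beta$ extends to a closed form on $M$, and $c=\mu\eta_N+[\beta]$ belongs to $2\pi H^1(M;\ZZ)$. Lemma \ref{lem:hodge} gives $\|[\beta]\|_N\la\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemma \ref{lem:upper} and \eqref{eq:wei}, it remains to show that $D_N(\eta_N)^2\la N\Psi$. Choose a mean-free $u$ and a frequency $\mu$ with $\|u\|=1$ and $\|(L-i\mu)u\|\le2\Psi$. By \eqref{eq:delta} and Lemma \ref{lem:upper}, $u$ is a $\delta$-quasimode with
\[
\delta\approx(N\Psi)^{1/2}\la N^{-(1-\gamma)/(2g)}.
\]
Let $c$ be given by Lemma \ref{lem:integer}. If $c=0$, then $|\mu|\la\delta/N$. In that case $u$ is a $\delta'$-quasimode with frequency zero, for some $\delta'\la\delta$, which contradicts Lemma \ref{lem:zero}. So $c\ne0$, and Lemmas \ref{lem:shear} and \ref{lem:integer} give $D_N(\eta_N)\la\delta$.
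\end{proof}

\section{The case of the torus flow}\label{sec:torus}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
We have $H=G_1+\vartheta G_2$, where
\[
G(z)=\Big(z_1-\tfrac13\sin z_1\,(2+\cos z_2),\ z_2-\tfrac13\sin z_2\,(2+\cos z_1)\Big).
\]
The matrix $DG$ is symmetric, and
\[
v\cdot DG(z)v=\frac23\sum_{i=1}^2(1-\cos z_i)v_i^2+\frac16\sum_\pm\big(1-\cos(z_1\pm z_2)\big)(v_1\pm v_2)^2 .
\]
For $z\ne0$ in $\TT^2$, at least two of the four weights are positive, so $DG$ is positive definite. Thus $G$ is strictly monotone on $\RR^2$. Since $G-\mathrm{id}$ is periodic, $G$ induces a homeomorphism of $\TT^2$, which is a diffeomorphism away from the origin.

At the origin, $G(z)=\frac16|z|^2z+O(|z|^5)$, and this expansion can be differentiated. Hence $G$ is quasiconformal and $\det DG=\frac1{12}|z|^4+O(|z|^6)$. The coordinates
\[
x=G_1+\vartheta G_2,\qquad y=-\vartheta G_1+G_2
\]
have $m^{-1}=(1+\vartheta^2)\det DG$, and $r$ is asymptotic to a multiple of $|z|^3$. They therefore give a flat model with $\Sigma=\{0\}$ and $\gamma=1/3$.

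Since $\vartheta$ is badly approximable,
\begin{equation}\label{eq:bad}
|k_1+\vartheta k_2|\,|k_2-\vartheta k_1|\gtrsim1\qquad\text{for }k\in\ZZ^2\setminus\{0\}.
\end{equation}
Indeed, both factors are $\gtrsim1/|k|$, and one of them is $\gtrsim|k|$. The period lattice of $X_N$ consists of the vectors $2\pi(N(k_1+\vartheta k_2),(k_2-\vartheta k_1)/N)$. By \eqref{eq:bad}, its nonzero vectors have length $\gtrsim1$ for every $N$. So we are in setting (T).

Represent cohomology classes by constant forms $c=c_x\dd x+c_y\dd y$. Then $\|c\|_N\asymp|c_x|/N+N|c_y|$. The elements of $2\pi H^1(\TT^2;\ZZ)$ are the classes of $k\cdot\dd G$ with $k\in\ZZ^2$, and \eqref{eq:bad} gives $|c_xc_y|\gtrsim1$ for the nonzero ones. By \eqref{eq:clock}, the components of $\eta_N$ are $O(N^{4/3})$ and $O(1)$.

If $\|t\eta_N-c\|_N+N^{1/3}|t|\le\delta$, it follows that $|c_x|\lesssim\delta N$ and $|c_y|\lesssim\delta N^{-1/3}$. Therefore $D_N(\eta_N)^2\gtrsim N^{-2/3}$. Proposition \ref{prop:key} now gives $\lambda(\nu)\asymp N^{-5/3}=\nu^{5/9}$.
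\end{proof}

\section{The case of a typical flow}\label{sec:typical}

Let $g\ge2$ and $\gamma=0$. We say that a class $\eta$ is \emph{Diophantine} for a translation surface $X$ if
\[
D_N(\eta)\ge N^{-\frac1{2g}-o(1)}\qquad\text{as }N\to\infty .
\]
This property is preserved if $\eta$ is multiplied by a nonzero constant. It is also preserved if we add to $\eta$ an element of the subspace
\[
\mathcal E=\{e\in H^1(M;\RR):\ \|e\|_N\le N^{o(1)}\}.
\]
The next lemma is proved in Appendix \ref{app}. We call a surface \emph{typical} if it satisfies its conclusions.

\begin{lemma}\label{lem:typical}
Lebesgue almost every translation surface $X$ of genus $g$ with simple zeros has the following properties.
\begin{enumerate}
\item It has a sequence of good scales as in {\rm(S)}.
\item There are a splitting $H^1(M;\RR)=\bigoplus_iE_i$ and real numbers $\theta_i$ such that $\|c\|_N=N^{o(1)}\sum_iN^{\theta_i}\|c_i\|_1$, uniformly in $c=\sum_ic_i$ with $c_i\in E_i$.
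\item Lebesgue almost every $\eta\in H^1(M;\RR)$ is Diophantine for $X$.
\end{enumerate}
\end{lemma}

\subsection{A single clock for all scales}
Suppose that $\omega+i\omega^*$ is holomorphic, with simple zeros, for some smooth complex structure on $M$. Near a zero, $x+iy=z^2$ in a smooth complex coordinate $z$. A smooth $2$-form $\Omega$ then has flat density $a(z)/r$ with $a$ smooth. Hence $X=(\omega,\omega^*)$ is a flat model with $\gamma=0$, whatever the smooth metric on $M$.

The construction of Lemma \ref{lem:clock} is linear in $m$, and the proof of \eqref{eq:clock} uses only upper bounds on $|m|$ and $|\nabla m|$. It therefore defines classes $\eta_N(\Omega)$ for every smooth $2$-form $\Omega$, with a factor $\|\Omega\|_{C^1}$ in \eqref{eq:clock}. We now replace these classes by a single one. The idea is that of the correction operators of \cite{MMY05,FU24}.

\begin{lemma}\label{lem:limit}
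If $X$ is typical, there is a linear map $\Lambda$ from smooth $2$-forms to $H^1(M;\RR)$, continuous in the $C^1$ norm, such that at good scales
\begin{equation}\label{eq:limit}
\|\Lambda(\Omega)-\eta_N(\Omega)\|_N\la\|\Omega\|_{C^1}.
\end{equation}
Moreover, $\int\omega\wedge\Lambda(\Omega)=\int\Omega$, and $\Lambda(\omega\wedge\beta)\in[\beta]+\mathcal E$ for every smooth closed $\beta$.
\end{lemma}

\begin{proof}
Let $\|\Omega\|_{C^1}\le1$, and put $e^k=\eta_{N_{k+1}}(\Omega)-\eta_{N_k}(\Omega)$. Outside the set $S_3$ of scale $N_k$, we have $m_0=m$ at both scales. Lemma \ref{lem:hodge} and \eqref{eq:clock} therefore give $\|e^k\|_{N_k}\le N_k^{o(1)}$. By Lemma \ref{lem:typical}(2), the components satisfy $\|e^k_i\|_1\le N_k^{-\theta_i+o(1)}$.

If $\theta_i>0$, the $i$-th component of $\eta_{N_k}(\Omega)$ converges, with error at most $N_k^{-\theta_i+o(1)}$. If $\theta_i\le0$, that component itself has size at most $N_k^{-\theta_i+o(1)}$. Define $\Lambda(\Omega)$ as the sum of the limits of the components with $\theta_i>0$. This map is linear and bounded, and it satisfies \eqref{eq:limit}.

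Since $\int\omega\wedge\eta_N(\Omega)\to\int\Omega$, the integral identity follows from \eqref{eq:limit} and the first bound in Lemma \ref{lem:hodge}. If $\Omega=\omega\wedge\beta$, its flat density is $\beta_y$. The second bound in Lemma \ref{lem:hodge}, applied to $\alpha^N-\beta$, gives $\|\eta_N(\Omega)-[\beta]\|_N\la1$. Hence $\|\Lambda(\Omega)-[\beta]\|_N\le N^{o(1)}$ at good scales, and by (S) at all scales.
\end{proof}

By \eqref{eq:D} and \eqref{eq:limit}, $D_N(\eta_N)\approx D_N(\Lambda(\dd A))$. Proposition \ref{prop:key} then shows that
\begin{equation}\label{eq:criterion}
\text{if $X$ is typical and $\Lambda(\dd A)$ is Diophantine for $X$, then \eqref{eq:main} holds.}
\end{equation}

\subsection{Deformations of closed forms}\label{sub:deform}
We identify divergence-free fields with closed $1$-forms. Such a form is \emph{Morse} if its zeros are nondegenerate. Near a Morse form the zero set $\Sigma_\omega$ moves smoothly, so the relative class
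\[
\mathsf p(\omega)=[\omega]\in H^1(M,\Sigma_\omega;\RR)
\]
is locally a smooth map into a fixed vector space. Its derivative in a direction $\beta$ is the relative class of $\beta$, because $\omega$ vanishes on $\Sigma_\omega$.

The class $\mathsf p$ determines $\omega$ locally up to diffeomorphism, as observed by Katok \cite{Kat73}. Indeed, let $\omega_t$ be a smooth path of Morse forms with constant $\mathsf p$. Then $\dot\omega_t=\dd\psi_t$, with $\psi_t=0$ on $\Sigma_{\omega_t}$. By nondegeneracy, there are smooth fields $W_t$ with $\omega_t(W_t)=-\psi_t$, and they can be chosen to depend linearly and continuously on $\psi_t$. Their flow pulls $\omega_t$ back to $\omega_0$. This construction is smooth in any additional parameters.

Now let $\omega_0$ be a Morse form that is harmonic for some metric, with conjugate form $\omega_0^*$. Fix a space $\mathcal F$ of closed forms that vanish near $\Sigma_{\omega_0}$ and represent each relative class once. The pairs
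\begin{equation}\label{eq:chart}
(\omega_0+\beta,\ \omega_0^*+\beta'),\qquad\beta,\beta'\in\mathcal F\text{ small},
\end{equation}
form a chart of period coordinates. Every $\omega$ close to $\omega_0$ has $\mathsf p(\omega)=\mathsf p(\omega_0+\beta)$ for a unique small $\beta\in\mathcal F$. Correcting the segment between these two forms by elements of $\mathcal F$ gives a path with constant $\mathsf p$. Thus $\omega$ is diffeomorphic to $\omega_0+\beta$.

By Lemma \ref{lem:typical} and Fubini's theorem, we obtain a neighborhood $\mathcal N$ of $\omega_0$ with two properties. Every $\omega\in\mathcal N$ is the real part of a translation surface. If $\mathsf p(\omega)$ lies outside a fixed Lebesgue null set, this surface can be chosen typical.

\subsection{Almost every velocity field}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
A closed streamline lies in an annulus of closed streamlines. This annulus supports a nonzero, smooth, mean-free first integral $u$. Then $\|Lu\|\lesssim\nu$, and \eqref{eq:wei} proves (1).

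For (2), let $\omega$ be the random form associated with \eqref{eq:random}, and let $\mathcal V_n$ be the span of $e_1,\dots,e_n$. Conditionally on $(\xi_j)_{j>n}$, the law of $\omega$ is absolutely continuous on a translate of $\mathcal V_n$. Let $\mathcal B$ be the Borel set of Morse forms that have no closed streamline and fail \eqref{eq:main}.

\smallskip
\emph{Step 1: reduction to translation surfaces.}
For large $n$, the fields in $\mathcal V_n$ span every tangent plane. By Sard's theorem, $\omega$ is almost surely Morse. Near a given Morse form, and for large $n$, the map $\mathsf p$ is a submersion on each translate of $\mathcal V_n$. So the law of $\mathsf p(\omega)$ is locally absolutely continuous. In particular, almost surely $\omega$ has nonzero integral over every nonzero class in $H_1(M,\Sigma_\omega;\ZZ)$.

Suppose that such a form has no closed streamline. Then it has no elliptic point. A saddle connection would have zero relative homology class, so it would be a loop. A loop at a nondegenerate saddle is bordered on one side by closed streamlines, which is impossible. We now use two classical results.
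\begin{itemize}
\item An area-preserving flow with nondegenerate zeros, no closed orbit and no saddle connection has all its nonconstant orbits dense \cite{Mai43}.
\item A closed Morse form is harmonic for some metric if every point where it does not vanish lies on a closed curve along which it is positive \cite{Cal69}.
\end{itemize}
Such a curve is obtained by closing a long orbit segment with a short transversal and tilting it slightly. Since the space of forms is second countable, it suffices to prove that $\mathcal B\cap\mathcal N$ has probability zero for each neighborhood $\mathcal N$ of Section \ref{sub:deform}.

For $\omega\in\mathcal N$, let $F_n(\omega)$ be the level set of $\mathsf p$ through $\omega$ in $(\omega+\mathcal V_n)\cap\mathcal N$. After shrinking $\mathcal N$, this is a manifold for all large $n$. Call $\omega$ \emph{$n$-thin} if $\mathcal B$ has zero volume in some neighborhood of $\omega$ in $F_n(\omega)$. This is a Borel condition. The $n$-thin points of $\mathcal B$ form a null set in each level set. By the coarea formula and Fubini's theorem, they have probability zero. It remains to prove that every $\omega\in\mathcal N$ with a typical flat model $X$ is $n$-thin for some $n$.

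\smallskip
\emph{Step 2: varying the clock.}
Fix such $\omega$ and $X$, and let $\Lambda$ be given by Lemma \ref{lem:limit}. For $\omega'\in F_n(\omega)$ close to $\omega$, there are diffeomorphisms $\Phi_{\omega'}$, smooth in $\omega'$, with $\Phi_\omega=\mathrm{id}$ and $\Phi_{\omega'}^*\omega'=\omega$. After pulling back the metric, $X$ is a flat model for the flow of $\omega'$. By \eqref{eq:criterion}, $\omega'\notin\mathcal B$ whenever
\[
\mathsf h(\omega'):=\Lambda(\Phi_{\omega'}^*\dd A)
\]
is Diophantine for $X$.

The smooth map $\mathsf h$ takes values in the hyperplane $\Pi=\{\eta:\int\omega\wedge\eta=\int_M\dd A\}$. By Lemma \ref{lem:hodge}, $\Pi$ is invariant under $\mathcal E$. The non-Diophantine classes form a null cone that is invariant under $\mathcal E$, so they define a null subset of $\Pi/\mathcal E$. It is therefore enough to show that, for large $n$, the map $\mathsf h:F_n(\omega)\to\Pi/\mathcal E$ is a submersion at $\omega$.

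The tangent space of $F_n(\omega)$ is $\mathcal V_n\cap\mathcal T$, where $\mathcal T=\{\dd\psi:\psi=0\text{ on }\Sigma_\omega\}$. Since $\mathcal T$ is closed and has finite codimension, the union of these tangent spaces is dense in $\mathcal T$. Differentiating $\Phi_{\omega'}^*\omega'=\omega$ shows that the derivative of $\mathsf h$ is
\begin{equation}\label{eq:derivative}
\dd\psi\longmapsto\Lambda\big(\dd(\iota_W\dd A)\big)\mod\mathcal E,\qquad\text{where }\omega(W)=-\psi .
\end{equation}
This does not depend on the choice of $W$. Indeed, if $\omega(W)=0$, then $\iota_W\dd A=\varphi\,\omega$ for a smooth function $\varphi$, as one checks at the saddles in coordinates with $\omega=\dd(z_1z_2)$. Lemma \ref{lem:limit} then gives $\Lambda(\dd\varphi\wedge\omega)\in\mathcal E$. Thus \eqref{eq:derivative} defines a continuous linear map on all of $\mathcal T$.

Let $\beta$ be any smooth closed form with $\int\omega\wedge\beta=0$. Then $\omega\wedge\beta$ is exact, so it equals $\dd(\iota_W\dd A)$ for some $W$. With $\psi=-\omega(W)$, Lemma \ref{lem:limit} shows that \eqref{eq:derivative} sends $\dd\psi$ to $[\beta]$ modulo $\mathcal E$. So \eqref{eq:derivative} is onto. By density, its restriction to $\mathcal V_n\cap\mathcal T$ is onto for large $n$. This proves (2).

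\smallskip
\emph{Step 3: harmonic fields.}
Let $\omega_0$ be harmonic with nondegenerate zeros. Every $\omega\in\mathcal N$ is the real part of a translation surface $(\omega,\omega^*)$. Along a closed streamline we would have $\int\omega^*>0$ and $\int\omega=0$. Then $\omega$ would vanish on a nonzero integer homology class, which by Step 1 has probability zero.
\end{proof}

\appendix

\section{Typical translation surfaces}\label{app}

We use the following results of Masur \cite{Mas82} and Veech \cite{Vee82}; see also \cite{Zor06}. The stratum of surfaces with simple zeros carries the Lebesgue measure of the period coordinates \eqref{eq:chart}. This measure is invariant under $X\mapsto X_N$, and it is finite on the set of surfaces of area at most any given constant. For almost every surface, the vertical flow is uniquely ergodic. As usual, we pass to a finite cover of the stratum to remove orbifold points.

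\begin{proof}[Proof of Lemma \ref{lem:typical}]
Fix a small relatively compact box $U$ in a chart \eqref{eq:chart}. It suffices to consider $X\in U$. By Birkhoff's theorem, for almost every $X\in U$ the set of $j\ge0$ with $X_{2^j}\in U$ has positive density. The corresponding scales $N_k$ satisfy (S), which proves (1).

By \eqref{eq:hodge}, the norms $\|\cdot\|_N$ and $\|\cdot\|_{N'}$ differ by a factor of at most $\max\{N/N',N'/N\}$. So the cocycle on $H^1(M;\RR)$ over the invertible map $X\mapsto X_2$ is bounded, and so is its inverse. Oseledets' theorem \cite{Ose68} gives a splitting into subspaces with exact exponential growth rates, whose angles decay subexponentially. This is (2).

For (3), we first show that $[\omega^*]$ is Diophantine for almost every $X=(\omega,\omega^*)$. On $U$, the Hodge norms are comparable to a fixed Euclidean norm $|\cdot|$. Fix a small $\eps>0$, and let $N=2^j$ and $\delta=N^{-1/(2g)-\eps}$. Suppose that $X_N\in U$ and $D_N([\omega^*])<\delta$. In the coordinates of $U$, the imaginary class $\mathsf y$ of $X_N$ has $|\mathsf y|\asymp1$. It also satisfies $|t\mathsf y-c|\lesssim\delta$ for some $|t|\le N\delta$ and some nonzero lattice point $c$. Hence $|c|\lesssim N\delta$, and $\mathsf y$ lies within $C\delta/|c|$ of the line $\RR c$. By invariance, the set of such $X$ has measure
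\[
\lesssim\sum_{0<|c|\lesssim N\delta}\Big(\frac\delta{|c|}\Big)^{2g-1}\lesssim N\delta^{2g}=N^{-2g\eps}.
\]
This is summable in $j$. By the Borel--Cantelli lemma, the Diophantine bound holds along the scales $N_k$ for almost every $X\in U$. Since $N_{k+1}=N_k^{1+o(1)}$, it then holds at all scales.

Next, for $N\ge1$ the integral in \eqref{eq:hodge} is comparable to
\[
N^{-2}\|\alpha\|_\flat^2+N^2\int\Big(\frac{\omega\wedge\alpha}{\omega\wedge\omega^*}\Big)^2\,\omega\wedge\omega^* .
\]
Changing $\beta'$ in \eqref{eq:chart} therefore changes all the norms $\|\cdot\|_N$ by a bounded factor, and it does not change the set of Diophantine classes. Apply Fubini's theorem in a box slightly larger than $U$. We find $r_0>0$ such that, for almost every $X\in U$, almost every $\eta$ with $\|\eta-[\omega^*]\|_1<r_0$ is Diophantine for $X$.

For almost every $X\in U$, this last statement also applies to every $X_{N_k}$. These surfaces have the same Diophantine classes as $X$. After rescaling by $N_k$, we see that almost every class in the open set
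\[
\mathcal O=\bigcup_k\big\{\eta:\ \|\eta-[\omega^*]\|_{N_k}<r_0N_k\big\}
\]
is Diophantine for $X$.

Finally, let $\beta$ be closed with $\int\omega\wedge\beta=\int\beta_y=0$. An $L^2$ function orthogonal to $\partial_y\psi$ for all $\psi\in C_c^\infty(M\setminus\Sigma)$ is invariant under the vertical flow, and hence constant. So $\|\beta_y+\partial_y\psi\|_\flat$ can be made arbitrarily small, and \eqref{eq:hodge} gives $\|[\beta]\|_N=o(N)$. It follows that $\mathcal O$ contains the hyperplane $\{\eta:\int\omega\wedge\eta=\int\omega\wedge\omega^*\}$. Countably many nonzero multiples of $\mathcal O$ then cover $\{\eta:\int\omega\wedge\eta\ne0\}$, which proves (3).
\end{proof}

\end{document}
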